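# $L^p$ boundedness of maximal averages over hypersurfaces in $\mathbf R^4$, with counterexamples in higher dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

Suppose $Q\subset\mathbf R^{n+1}$ is a smooth hypersurface with surface measure $\sigma$, and $\phi\ge0$ is a smooth compactly supported function on $Q$. We ask for which $p>2$ the operator
$$Mf(y)=\sup_{t>0}\Big|\int_Q f(y-tq)\phi(q)\,d\sigma(q)\Big|\tag{1.1}$$
is bounded on $L^p$. The question is local and invariant under linear maps. So near a point $q_0$ we take $Q$ to be the graph of a function $g$ defined near $x_0\in\mathbf R^n$, with $\nabla g(x_0)=0$. We call $q_0$ *transversal* if the affine tangent plane at $q_0$ misses the origin, that is, if $g(x_0)\ne0$.

The subject began with the theorems of Stein [St1] and Bourgain [B] for spheres and circles. Sogge [So] obtained all $p>2$ when one principal curvature is nonzero. For flatter hypersurfaces the answer depends on the order of contact with hyperplanes, which we measure in two ways.

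**Definition 1.1.** The *height* $h(q_0)$ is the infimum of the $h>0$ for which $|g-g(x_0)|^{-1/h}$ is integrable near $x_0$. The *uniform height* $h^*(q_0)$ is the infimum of the $h\ge2$ for which there are a neighborhood $U$ of $x_0$ and a constant $C$ with
$$|\{x\in U:|g(x)-\ell(x)|\le\delta\}|\le C\delta^{1/h}\quad\text{for all affine }\ell\text{ and all }\delta>0.\tag{1.2}$$

Clearly $h^*(q_0)\ge\max(2,h(q_0))$. Both heights are finite exactly when $Q$ is of finite type at $q_0$. In $\mathbf R^3$ the following is known.

**Theorem [IkKeMu], [G2].** If $n=2$ and $\phi$ is supported sufficiently near $q_0$, then $M$ is bounded on $L^p$ for $p>\max(2,h(q_0))$.

Ikromov, Kempe and Müller [IkKeMu] proved this at transversal points. Greenblatt [G1] proved it without transversality outside two exceptional situations, and removed the exceptions in [G2].

Two conjectures describe what has been expected in higher dimensions; see [IoSa1], [IoSa2].

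* The *Iosevich–Sawyer conjecture* says that for $p>2$, $M$ is bounded on $L^p$ whenever $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{loc}(Q)$ for every hyperplane $H$ missing the origin. Iosevich and Sawyer showed that this condition is necessary where $\phi>0$.
* The *Stein–Iosevich–Sawyer conjecture* says that if the Fourier transform of the surface measure is $O(|\xi|^{-1/h})$ with $h\ge2$, then $M$ is bounded for $p>h$.

For $n\ge3$ there are sharp results for special classes, such as convex hypersurfaces of finite line type [IoSa2] and polynomial graphs in $\mathbf R^4$ whose Gaussian curvature vanishes identically [IkTo]. Oh [O] proved the second conjecture for $h=2$. For a class of real-analytic hypersurfaces, [G3] shows that the second conjecture implies the first. Near a nontransversal point of a real-analytic hypersurface, $M$ is bounded for all $p>2$ ([Z] for $n=2$, [LLOO] in general).

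Our first two theorems determine the dimensions in which the height governs $M$.

**Theorem 1.1.** Let $Q$ be any smooth hypersurface in $\mathbf R^4$. Then $M$ is bounded on $L^p$ provided $p>\max(2,h(q))$ for every $q\in\operatorname{supp}\phi$.

No transversality, curvature or analyticity is assumed. The exponent is sharp at transversal points with $h(q)\ge2$ and $\phi(q)>0$. For transversal hypersurfaces in $\mathbf R^4$, the theorem gives the Iosevich–Sawyer conjecture up to the endpoint. If $Q$ is also real-analytic no endpoint is lost, since the integrability condition is then open in $p$.

**Theorem 1.2.** Theorem 1.1 and the Iosevich–Sawyer conjecture are false in $\mathbf R^{n+1}$ for every $n\ge4$. More precisely, there are transversal hypersurfaces $Q$ and cutoffs $\phi$ with the following properties.

**a)** For $n\ge4$ and any even $k\ge4$: $Q$ is smooth, $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{loc}(Q)$ for every hyperplane $H$ and every $p>2k/3$, and $M$ is unbounded on $L^p$ for $p<k$.

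**b)** For $n\ge5$: $Q$ is the graph of a polynomial, $\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{loc}(Q)$ for every $H$ and every $p>2$, and $M$ is unbounded on $L^p$ for $p<256/127$.

The uniform height, on the other hand, determines the critical exponent to within $1/4$ in every dimension. At a transversal point $q$ with $\phi(q)>0$, boundedness for some $p\ge2$ forces $p\ge h^*(q)$ (see section 6). In the other direction we have the following.

**Theorem 1.3.** Let $n$ be arbitrary, and suppose $h^*(q)\le h<\infty$ on $\operatorname{supp}\phi$. Then $M$ is bounded on $L^p$ for
$$p>h+\frac{h-2}{4h-5},$$
and in particular for $p\ge h+\frac14$. If $n=3$, then $M$ is bounded for all $p>h$.

Suppose $\phi_0\ge0$ is a cutoff that is positive on $\operatorname{supp}\phi$, and $|\widehat{\phi_0\sigma}(\xi)|\le C|\xi|^{-1/h}$ with $h\ge2$. Then (1.2) holds, as one sees by majorizing the indicator of a slab by a band-limited function of one variable. So Theorem 1.3 proves the Stein–Iosevich–Sawyer conjecture in $\mathbf R^4$ in this form, and proves it with a loss of less than $1/4$ in all dimensions.

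Theorem 1.1 follows from Theorem 1.3 and the next stability result.

**Theorem 1.4.** If $n=3$, then $h^*(q_0)=\max(2,h(q_0))$.

We do not remove the loss in Theorem 1.3 for $n\ge4$. Nor do we decide the Iosevich–Sawyer conjecture for real-analytic hypersurfaces in $\mathbf R^5$.

**Strategy of the Proof.**

We use no damping factors. At frequency $1/\delta$, the part of $Q$ above a set $\Omega$ contributes $|\Omega|$ to the $L^\infty$ norm of the maximal operator. By the stationary set theorem of Basu, Guo, Zhang and Zorin-Kranich [BaGuZhZo], it contributes $\delta^{-1/2}B$ to the $L^2$ norm, where $B$ is the largest measure of a set $\{x\in\Omega:|g-\ell|\le\delta\}$. We therefore look for a subdivision in which $|\Omega|^{p-2}B^2$ is at most about $\delta$. Losses of $\delta^{-\epsilon}$ are recovered by interpolating with a local smoothing estimate, as in [O].

Section 2 constructs the subdivision. Section 3 shows that if $g-\ell$ is very small on a large part of a piece, then it is fairly small on a thickening of the whole piece, whose measure is limited by (1.2). Section 4 deduces Theorem 1.3. Section 5 proves Theorem 1.4, using the subdivision again together with Karpushkin's theorem [K]. The counterexamples are in section 6. They use the instability found by Varchenko [V], in which an isolated zero opens into a small sphere of zeros.

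## 2. Lemmas about semialgebraic functions; subdivision into cells

In sections 2 and 3 we fix $n$, a degree $D$, an exponent $h\ge2$ and a small $\eta>0$. For $0<\delta<\frac12$ put $\theta=\delta^\eta$. All semialgebraic sets and functions are understood to have complexity bounded independently of $\delta$. We refer to [BoCoRo] for standard facts about them. *Few* means $O(|\log\delta|^C)$, and a semialgebraic set of measure $O(\delta)$ is *negligible*.

We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $\delta$. We write $X\lessapprox Y$ if $X\lesssim\theta^{-C'}Y$, where **$C'$ depends only on $n,D,h$**, and not on $\eta$ or on any complexity. The two-sided versions are $\sim$ and $\approx$. Note that $|\log\delta|^C\lessapprox1$.

**Definition 2.1.** A *cell* with sides $l_1,\dots,l_n$ is the image of $(0,1)^n$ under a map $\Psi(z)=x$ of the form
$$x_i=a_i(x_1,\dots,x_{i-1})+z_i\,b_i(x_1,\dots,x_{i-1}),\qquad l_i\le b_i\le2l_i,$$
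with $a_i,b_i$ continuous and semialgebraic. Thus $\Psi$ multiplies measures by a factor comparable to $A=l_1\cdots l_n$.

**Lemma 2.1.** A semialgebraic subset of $[-1,1]^n$ is a disjoint union of few cells and few negligible sets.

**Proof.** Up to a null set, it is a union of boundedly many sets $\{x'\in S,\ a(x')<x_n<a(x')+b(x')\}$. The part where $b<\delta$ is negligible. Split the rest of $S$ according to the dyadic size of $b$, and use induction on $n$. ∎

**Definition 2.2.** Let $m=10(n+D)$. A function $f$ is *regular* at $z_0$ if the cube of side $\theta$ centered at $z_0$ lies in $(0,1)^n$, and on this cube $f$ is $C^m$ with $|\partial^\alpha f|\le\theta^{-|\alpha|}|f|$ for $|\alpha|\le m$.

The values of a regular function on this cube are all comparable. In particular it vanishes there nowhere or identically.

**Lemma 2.2.** A semialgebraic function on $(0,1)^n$ is regular outside a semialgebraic set of measure $O(\theta)$.

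**Proof.** Suppose a semialgebraic function of bounded complexity satisfies $f'>f>0$ on $(0,L)$. Then $L$ is bounded. Otherwise we could choose such functions $f_L$ semialgebraically in $L$, and $f_L(2L/3)/f_L(L/3)\ge e^{L/3}$ would be a semialgebraic function of exponential growth.

After rescaling, this shows that $\{|\partial_if|>\theta^{-1}|f|\}$ meets almost every line in the $i$th direction in boundedly many intervals of length $O(\theta)$. So this set has measure $O(\theta)$. Take the union of these sets for $f$ and its derivatives, together with the boundary of the cube and the set where $f$ is not $C^m$. Its $n\theta$-neighborhood still has measure $O(\theta)$, by the volume estimate for neighborhoods of algebraic sets [W] applied to its boundary. ∎

The next lemma is a Remez inequality whose exponent does not depend on complexity.

**Lemma 2.3.** Let $f_0,\dots,f_k$, with $k\le n+1$, be semialgebraic functions and $X$ a semialgebraic vector field on $(0,1)^n$. There is a bounded list of semialgebraic functions with the following property. Suppose they are regular at $z_0$, and $|X|\lessapprox1$ on the corresponding cube. Let $c:I\to\mathbf R^n$ be an integral curve of $X$ in this cube, with $|I|$ less than a suitable number $\approx1$. If $f$ is a linear combination of $f_0,\dots,f_k$ and $|f\circ c|\le E$ on a set of measure $1/N$, then
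$$|X^jf|\lessapprox N^kE\quad\text{along }c,\qquad0\le j\le2D.$$

**Proof.** We use the classical Frobenius factorization. Define successively $u_i=(X-a_{i-1})\cdots(X-a_0)f_i$ and $a_i=Xu_i/u_i$, with $a_i=0$ where $u_i=0$. The list consists of the $u_i$ and the coefficients of $X$. On the cube, $(X-a_k)\cdots(X-a_0)f=0$, and the $a_i$ and their derivatives are $\lessapprox1$.

Thus $f\circ c$ solves a monic linear equation of order $k+1$ with coefficients $\lessapprox1$. Let $\Lambda$ be the largest of the numbers $|(f\circ c)^{(i)}|$, $0\le i\le k$, at one point of $I$. If $I$ is short enough, the derivative attaining $\Lambda$ stays above $\Lambda/2$ on $I$, and all derivatives of order at most $2D$ are $\lessapprox\Lambda$. The one-dimensional sublevel set estimate gives $\Lambda\lesssim N^kE$. ∎

We also use a version for boxes. Suppose the lemma applies with the same $k$ in each coordinate direction of a box with sides $\approx1$, and $|f|\le E$ on a subset of measure $1/N\ge\delta^C$. Then $|f|\lessapprox N^kE$ on the box. Indeed, dyadic pigeonholing gives a number $N'$ and a set of measure $\gtrapprox N'/N$ of parallel lines, each meeting the subset in measure at least $1/N'$. Apply the lemma on these lines and use induction on the dimension.

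**Lemma 2.4.** Suppose each cell is assigned a bounded list of semialgebraic functions on $(0,1)^n$, with complexity bounded in terms of that of the cell. Then $[0,1]^n$ is a disjoint union of few semialgebraic sets $\Omega$, each of which is either negligible or of the following form.

After a permutation of the coordinates, $\Omega=\Psi(G)$, where $\Psi$ defines a cell and $G\subset(0,1)^n$. At each point of $G$, the listed functions and the components of $\Psi$ are regular, and on the corresponding cube
$$l_1\gtrapprox l_2\gtrapprox\dots\gtrapprox l_n,\qquad|\partial_{z_i}\Psi|\lessapprox l_i.\tag{2.1}$$

**Proof.** Start with a cell of volume $\sim A_0$, given by a map $\Psi_0$. Discard the null set where $\Psi_0$ is not differentiable. At each remaining point, order the rows $\nabla x_i$ of $D\Psi_0$ so that each is as far as possible from the span of the preceding ones. These distances satisfy $L_1\ge\dots\ge L_n$ and $\prod L_i\sim A_0$.

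Split the cell according to this ordering, and apply Lemma 2.1 to each part with the coordinates so ordered. Set aside the new cells of volume less than $\theta A_0$. For any other new cell, given by $\Psi$, let $G$ be the set provided by Lemma 2.2 on which the listed functions and the components of $\Psi$ and of $\Theta=\Psi_0^{-1}\circ\Psi$ are regular. Set aside the image of the complement of $G$.

Since $\Theta$ is bounded, $|D\Theta|\lessapprox1$ on the cubes centered in $G$. Since $\Psi$ is triangular, $\partial_{z_i}\Theta$ is orthogonal to the first $i-1$ rows of $D\Psi_0$. Hence $l_i\le|\partial_{z_i}\Psi|\lessapprox L_i$. But $\prod l_i\gtrapprox\prod L_i$, so $l_i\approx L_i$ for each $i$. This gives (2.1).

The sets we have set aside are few, and their total measure is $O(|\log\delta|^C\theta A_0)$. Apply Lemma 2.1 to them and repeat the construction. After $\lceil2/\eta\rceil$ rounds the remaining sets are negligible. ∎

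Inverting the triangular matrix $D\Psi$, we see that (2.1) implies
$$|\nabla_xz_i|\lessapprox1/l_i.\tag{2.2}$$

## 3. Sublevel set estimates on cells

From here to the end of section 4, let $p=h$ if $n=3$, and $p=h+\frac{h-2}{4h-5}$ otherwise.

**Theorem 3.1.** Let $g$ be a polynomial of degree at most $D$ with coefficients $O(1)$. Then $[0,1]^n$ is a disjoint union of few semialgebraic sets $\Omega$ with the following property. Let $F=g-\ell$, where $\ell$ is affine with coefficients $O(1)$. Suppose $K\ge1$ and
$$|\{x\in[-1,2]^n:|F(x)|\le E\}|^h\le KE\quad\text{for all }E\ge\delta.\tag{3.1}$$
Then, with $C(h)$ depending only on $h$,
$$|\Omega|^{p-2}\,|\{x\in\Omega:|F(x)|\le\delta\}|^2\lessapprox K^{C(h)}\delta.\tag{3.2}$$

**Proof.** We use Lemma 2.4. The list consists of the functions $(\partial^\alpha g)\circ\Psi$, the functions declared regular below, and those required by the applications of Lemma 2.3 below. None of these depends on $\ell$.

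Let $B$ be the measure of the sublevel set in (3.2). We may assume $B\ge\delta$ and $\Omega=\Psi(G)$. Put $s=l_n$, so that $A\le s\le1$. Cover $G$ by $\lessapprox1$ cubes centered in $G$, with side $\approx1$ so small that regularity and Lemma 2.3 are available on their fourfold dilates. Choose one of them, $\Delta$, such that $|F|\le\delta$ on a subset of $\Psi(\Delta)$ of measure $\gtrapprox B$.

**Reduction to scale $s$.**

Let $J(x)=\max_\alpha s^{|\alpha|}|\partial^\alpha F(x)|$. Since $F$ is a polynomial, $J(x)\sim J(x')$ when $|x-x'|\le s$. For $|\alpha|\ge2$ we have $\partial^\alpha F=\partial^\alpha g$, so regularity and (2.2) give $s|\nabla\partial^\alpha F|\lessapprox|\partial^\alpha F|$ on $\Psi(4\Delta)$. Hence at each point of this set, some directional derivative of $F$ of order $j\le2$ is $\gtrapprox s^{-j}J$.

Tile $\mathbf R^n$ by sufficiently small cubes of side $\approx s$. A tile meeting $\Psi(\Delta)$ lies in $\Psi(2\Delta)$, and the lower bound for the derivative persists on it. So $|F|\le\delta$ on a fraction $\lessapprox(\delta/(\delta+J))^{1/2}$ of the tile. Pigeonholing the size of $\delta+J$, we find $E_1\ge\delta$ such that
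$$B\lessapprox\Big(\frac\delta{E_1}\Big)^{1/2}\frac AN,\qquad\text{where }\ \frac1N=|\{z\in2\Delta:J(\Psi(z))\le E_1\}|.$$
In particular $1\le N\lessapprox1/\delta$. It now suffices to prove
$$A^p\lessapprox K^{C(h)}E_1N^2.\tag{3.3}$$

Each $\partial_iF$ lies in the span of $1$ and $\partial_ig$, so the box version of Lemma 2.3 applies to it with $k=1$. Together with regularity, this gives on all of $\Psi(4\Delta)$
$$|F|+|\nabla F|\lessapprox E_0:=NE_1/s,\qquad|\partial^\alpha F|\lesssim\min(1,E_1s^{-|\alpha|})\quad(|\alpha|\ge2).\tag{3.4}$$

**The bound for general $n$.**

Here $p=h+\frac{h-2}{4h-5}$. If $E_0\ge1$, then $A^p\le s\le NE_1$ and we are done. Otherwise write $s=E_1^a$ and $N=E_1^{-\nu}$ with $a,\nu\ge0$. Then $E_0=E_1^u$, where $u=1-a-\nu\in(0,1]$.

Take the image of a slice $z_n=\text{const}$ of $\Delta$, and thicken it by $s^u$ in the $x_n$ direction. The resulting set has measure $\approx As^{u-1}$. For $b\ge2$, (3.4) gives $|\partial_n^bF|s^{ub}\lesssim E_1^u$ on the slice. So $|F|\lessapprox E_1^u$ on the thickened set, and (3.1) yields $A\lessapprox KE_1^{u/h+a(1-u)}$. This exponent satisfies
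$$\frac uh+a(1-u)=\frac1h-(a+\nu)\Big(\frac1h-a\Big)\ge\frac1h-\frac1{4h^2}-\frac\nu h.$$
Applying (3.1) to the set $\{J\le E_1\}$ also gives $A\lesssim KE_1^{1/h-\nu}$. Therefore
$$\frac{A^p}{E_1N^2}\lessapprox K^pE_1^{\Lambda(\nu)},\qquad\Lambda(\nu)=\frac ph-1+2\nu-p\min\Big(\nu,\frac1{4h^2}+\frac\nu h\Big).$$
Since $2\le p\le2h$, the function $\Lambda$ is smallest at $\nu=\frac1{4h(h-1)}$. Its value there is $\frac{p-h}h-\frac{p-2}{4h(h-1)}=0$. This proves (3.3).

**The case $n=3$: bounds along the cell.**

Now $p=h$. Write $l=l_2$, so that $A=l_1ls$. Fix $z_3$ so that the corresponding slice of $\{z\in2\Delta:J\circ\Psi\le E_1\}$ has area at least $1/N$. The image of this slice of $4\Delta$ is a graph $\Sigma=\{x_3=\psi(x_1,x_2)\}$, with $|\nabla\psi|\lessapprox1$.

We take $\partial_2\psi$ and $\partial_2^2\psi$ to be regular as functions of $z$. The vector fields $l\partial_{x_1}$ and $l\partial_{x_2}$, taken with $z_3$ fixed, have size $\lessapprox1$ in the $z$ coordinates by (2.2).

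Tile the $(x_1,x_2)$ plane by sufficiently small squares of side $\approx l$, and pigeonhole the density of the slice in these squares. We obtain $N_1,N_2\ge1$ with $N_1N_2=N$, and a family of squares under $\Sigma$, such that:

* $J\lesssim E_1$ on $\Sigma$ above a fraction $\gtrapprox1/N_2$ of each square;
* the $z_1$ coordinates of the points of the squares fill a set $I$ of measure $\gtrapprox1/N_1$.

Since $J$ is essentially constant at scale $s$, the fraction in the first statement is always $\gtrapprox(s/l)^2$. Decreasing $N_2$ if necessary, we may thus assume $N_2\lessapprox(l/s)^2$. Define
$$E_2=N_2^3E_1,\qquad E_3=N_1^4E_2.$$

Along a line in the $x_i$ direction, $i=1,2$, the function $F|_\Sigma$ lies in the span of the four functions $1,x_i,\psi,g|_\Sigma$. Also $\partial_3F$ lies in the span of two functions. Lemma 2.3 therefore gives
$$|F|\lessapprox E_2,\qquad s|\partial_3F|\lessapprox N_2E_1\qquad\text{on }\Sigma\text{ above each square.}\tag{3.5}$$

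Let $T=(0,1,\partial_2\psi)$. Lemma 2.3 in the $z_2$ direction gives $|F|+l|T\cdot\nabla F|\lessapprox E_2$ on the part of $\Sigma$ where $z_1\in I$. Now use the lemma in the $z_1$ direction. The function $F$ lies in the span of five functions, and $T\cdot\nabla F$ in the span of three. Hence
$$|F|\lessapprox E_3,\qquad l|T\cdot\nabla F|\lessapprox N_1^2E_2\qquad\text{on }\Sigma.\tag{3.6}$$

Put
$$Y=\frac{A^h}{E_1N^2},\qquad R=(N_2N_1^2)^{1/h},\qquad W=AR,$$
so that $W^h=YE_3$. We must show $Y\lessapprox K^{C(h)}$, and may assume $Y\ge1$.

We first dispose of large $W$. By (3.1) and (3.4), $A^h\lessapprox KE_0$, so $A^{h+1}\lessapprox KNE_1$. Since $3h\ge2h+2$ and $E_3\le N^4E_1$, it follows that $Y^3\lessapprox K^2/E_3$. Equivalently, $Y^2W^h\lessapprox K^2$. Let $h'$ be the least multiple of $1/6$ exceeding $h$. The last inequality finishes the proof unless
$$KW^{h'-h}\le c\,\theta^{C_1},\tag{3.7}$$
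where we are free to take $c$ small and $C_1=C_1(D,h)$ large. So assume (3.7). Since $E_3\le W^h$, the quantity $KE_3$ obeys the same bound.

We will find a subset of $[-1,2]^3$ of measure $\gtrapprox W$ on which $|F|\lessapprox KE_3$. Then (3.1) gives $Y\lessapprox K^2$.

**The case $n=3$: thickening one square.**

Let $\Sigma_0$ be the part of $\Sigma$ above one of the squares, and let $\bar x$ be the point above its center. Define
$$\gamma_b=\sup_{\Sigma_0}|\partial_3^bF|,\qquad\omega(t)=E_2+\sum_{b=0}^D\gamma_bt^b,\qquad\kappa=l^2|\partial_2^2\psi(\bar x_1,\bar x_2)|.$$
Note that $\kappa\lessapprox l$. Put
$$s_1=N_2^{1/h}s,\qquad t=\min(\max(s_1,\kappa),Rs),\qquad S=Rs/t.$$
Then $s_1\le t\lessapprox l$ and $1\le S\le N_1$. Also $t^3\lessapprox l^2t\lessapprox W$, so $t<1$. Applying (3.1) to the vertical $t$-neighborhood of $\Sigma_0$ gives
$$(l^2t)^h\lessapprox K\omega(t).\tag{3.8}$$

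We claim that
$$\omega(t)\lessapprox(t/s_1)^{2h}E_2+(l^2t)^{h'}.\tag{3.9}$$
By (3.4) and (3.5), $\gamma_bs_1^b\lessapprox E_2$ for $b\le3h$. For $b>3h$ we have $\gamma_bt^b\lesssim t^b\lessapprox(l^2t)^{h'}$. This proves (3.9) when $t=s_1$.

Otherwise $s_1<t\le\kappa$, and we use the curvature of $\Sigma_0$. Expanding $F$ in powers of $x_3-\psi$ along a tangent line gives
$$F(\bar x+l\tau T(\bar x))=\sum_j\frac{c_j(\tau)\,w(\tau)^j}{j!}.$$
Here $c_j(\tau)$ is the value of $\partial_3^jF$ on $\Sigma$ above $(\bar x_1,\bar x_2+l\tau)$, and $w(\tau)$ is the height of the line over $\Sigma$. We have $w(0)=w'(0)=0$ and $|w''(0)|=\kappa$. By regularity and Lemma 2.3, the derivatives of $w$ at $0$ are $\lessapprox\kappa$ and those of $c_j$ are $\lessapprox\gamma_j$.

Take $2b$ derivatives at $\tau=0$, where $2\le b\le D$. The left side is $\lessapprox l^{2b}$. On the right, the terms with $j>b$ vanish and the term with $j=b$ has size $\sim\gamma_b\kappa^b$. Thus
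$$\gamma_b\kappa^b\lessapprox l^{2b}+\sum_{j<b}\gamma_j\kappa^j.$$
Since $t\le\kappa$, this remains true with $t$ in place of $\kappa$. Combining it with $\gamma_bt^b\lesssim t^b$, we get
$$\gamma_bt^b\lessapprox(l^2t)^{b/2}+\sum_{j<b}\gamma_jt^j.$$
By induction on $b$, every term of $\omega(t)$ with $b>2h$ is $\lessapprox(l^2t)^{h'}+\sum_{j\le2h}\gamma_jt^j$. This proves (3.9).

By (3.8), $(l^2t)^{h'}\lessapprox KW^{h'-h}\omega(t)$. So (3.7) lets us absorb the last term of (3.9), and
$$\omega(t)\lessapprox(t/s_1)^{2h}E_2=S^{-2h}E_3.\tag{3.10}$$

**The case $n=3$: thickening the whole cell.**

Note first that by (3.4),
$$Rs\,|\partial_3F|\lessapprox RNE_1\le E_3\qquad\text{on }\Sigma.\tag{3.11}$$
Suppose $S=1$, so that $t=Rs$. For $b\ge2$, regularity gives $|\partial_3^bF|\lesssim\gamma_b$ on all of $\Sigma$. By (3.6), (3.10) and (3.11), $|F|\lessapprox E_3$ on the vertical $t$-neighborhood of $\Sigma$. This set has measure $\approx W$, as required.

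Suppose now $S>1$, so that $t\ge\kappa$. For $x\in\Sigma$ write
$$F(x+\alpha T(x)+\beta\mathbf e_3)=\sum_{a,b}f_{ab}(x)\alpha^a\beta^b.\tag{3.12}$$
Since $t\ge\kappa$, at $x=\bar x$ this polynomial is $\lessapprox\omega(t)$ on a centered rectangle with sides $\approx l$ and $\approx t$. Hence $|f_{ab}(\bar x)|l^at^b\lessapprox\omega(t)$. For $a+b\ge2$ the function $f_{ab}$ does not depend on $\ell$, and we take it to be regular. So the same bound holds on all of $\Sigma$. We also have $|f_{ab}|\lessapprox1$.

By (3.8) and (3.10), $(Slt)^{2h}\lessapprox KS^{2h}\omega(t)\lessapprox KE_3$, so $Slt<1$. Choose $u\in(0,1)$ with $(lt)^u=Slt$. Interpolating the two bounds for $f_{ab}$, and using $(lt)^{2h}\lessapprox K\omega(t)$ again, we get for $a+b\ge2$
$$|f_{ab}|\,l^{ua}t^{ub}\lessapprox\omega(t)^u\lessapprox K(lt)^{2h(u-1)}\omega(t)=KS^{2h}\omega(t)\lessapprox KE_3.$$
Since $l^u\le Sl\le N_1l$ and $t^u\le St=Rs$, the three terms with $a+b\le1$ obey the same bound, by (3.6) and (3.11).

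Thus (3.12) is $\lessapprox KE_3$ whenever $|\alpha|\le l^u$ and $|\beta|\le t^u$. These parallelograms lie in planes $x_1=\text{const}$. Shrink them by a factor $\approx1$ so that they lie in $[-1,2]^3$. Their union then has measure $\gtrapprox l_1(lt)^u=W$. This completes the proof of Theorem 3.1. ∎

**Corollary 3.2.** Let $g$ be smooth and satisfy (1.2), and let $U'\Subset U$ and $\epsilon>0$. There is an $\epsilon_1>0$ such that for small $\delta$, the set $U'$ is covered by $O(\delta^{-\epsilon})$ disjoint semialgebraic sets $\Omega$ of diameter $O(\delta^{\epsilon_1})$, each satisfying
$$|\Omega|^{p-2}B(\Omega)^2\lesssim\delta^{1-\epsilon},\qquad B(\Omega)=\sup_{|\nabla\ell|\le1}|\{x\in\Omega:|g-\ell|\le\delta\}|.\tag{3.13}$$

**Proof.** Cover $U'$ by disjoint cubes of side $\delta^{\epsilon_1}$. On the triple of each cube, $g$ is within $O(\delta^2)$ of a Taylor polynomial of degree $D=\lceil2/\epsilon_1\rceil$. Rescale the cube to $[0,1]^n$. Then (3.1) holds with $K=C\delta^{-nh\epsilon_1}$, and we apply Theorem 3.1 with $2\delta$ in place of $\delta$. Since $C(h)$ does not depend on $D$, all losses are at most $\delta^{-\epsilon}$ if we choose first $\epsilon_1$ and then $\eta$ small. ∎

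## 4. $L^\infty$ and $L^2$ estimates

After a partition of unity, $\mu=\phi\,d\sigma$ is the measure $a(x)dx$ on the graph of $g$, where $a$ is smooth with small support and $|\nabla g|\le\frac14$ there. Write $\nu_t$ for the dilate of a measure $\nu$ by $t$.

Let $P_\lambda$ be a smooth frequency cutoff to the region $|\xi_{n+1}|\sim\lambda$, $|\xi'|\le|\xi_{n+1}|$, and set
$$M_\lambda[\nu]f=\sup_{1\le t\le2}|P_\lambda f*\nu_t|.$$
The function $\hat\mu$ and its derivatives decay rapidly where $|\xi'|\ge\frac12|\xi_{n+1}|$. By the usual Littlewood–Paley argument ([St2], Chapter XI), $M$ is therefore bounded on $L^r$, $2\le r<\infty$, as soon as
$$\|M_\lambda[\mu]\|_{L^r\to L^r}\lesssim\lambda^{-c}\quad\text{for some }c>0\text{ and all }\lambda\ge1.\tag{4.1}$$

**Lemma 4.1.** If $Q$ is of finite type, then (4.1) holds for all sufficiently large finite $r$.

**Proof.** We use the local smoothing theorem of Mockenhaupt, Seeger and Sogge [MSeSo]. It provides $c_0>0$ such that, for a smooth compactly supported measure $\nu$ on a plane curve with nonvanishing curvature,
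$$\|f*\nu_t\|_{L^6(\mathbf R^2\times[1,2])}\le C\Lambda^{-1/6-c_0}\|f\|_6\quad\text{when }\operatorname{supp}\hat f\subset\{|\xi|\ge\Lambda\}.$$
The constant is uniform when the data are bounded in $C^\infty$ and the curvature is bounded below. Translating the curve does not change the left side.

Choose coordinates so that $\partial_1^kg\ne0$ on $\operatorname{supp}a$ for some $k\ge2$. For a small $\zeta>0$, split $\mu=\mu'+\mu''$ smoothly, with $|\partial_1^2g|\le2\lambda^{-\zeta}$ on the support of $\mu'$ and $|\partial_1^2g|\ge\lambda^{-\zeta}$ on that of $\mu''$. The mass of $\mu'$ is $O(\lambda^{-\zeta/k})$. Sobolev's inequality in $t$ gives $\|M_\lambda[\mu']\|_{L^r\to L^r}\lesssim\lambda^{1/r-\zeta/k}$, which suffices for large $r$.

For $\mu''$, fix $x_2,\dots,x_n$ and cut the $x_1$ line smoothly into intervals of length $c\lambda^{-\zeta}$. Each resulting plane arc is an affine image of an arc from a uniform family as above, and the inverse of the linear part has norm $O(\lambda^{3\zeta})$. By Minkowski's inequality,
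$$\|P_\lambda f*\mu''_t\|_{L^6(\mathbf R^{n+1}\times[1,2])}\lesssim\lambda^{-(1-3\zeta)(1/6+c_0)}\|f\|_6.$$
The $t$ derivative satisfies the same bound with an extra factor $\lambda$. For small $\zeta$, Sobolev's inequality gives a negative power of $\lambda$ for the $L^6$ norm of $M_\lambda[\mu'']$. Interpolation with $L^\infty$ extends this to $6\le r<\infty$. ∎

For the $L^2$ estimate we use the following.

**Theorem 4.2 [BaGuZhZo].** If $\Phi$ is a bounded semialgebraic function on $[0,1]^d$, then
$$\Big|\int_{[0,1]^d}e^{i\Phi}\Big|\le C\sup_b|\{b\le\Phi\le b+1\}|,$$
where $C$ depends only on $d$ and the complexity of $\Phi$.

The same holds with the cube replaced on both sides by a semialgebraic subset: define $\Phi=Lx_1$ off the subset and let $L\to\infty$. One may also insert a bounded polynomial amplitude on the left, by integrating over the regions under the graphs of its positive and negative parts.

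**The proof of Theorem 1.3.**

The exponent $p$ depends continuously on $h$. So after increasing $h$ slightly and localizing, we may assume (1.2) holds near $\operatorname{supp}a$. Apply Corollary 3.2 with $\delta=1/\lambda$, and let $\mu_\Omega$ be the part of $\mu$ above $\Omega$. Trivially,
$$\|M_\lambda[\mu_\Omega]\|_{L^\infty\to L^\infty}\lesssim|\Omega|.$$

On $\Omega$, the functions $g$ and $a$ are within $O(\lambda^{-2})$ of polynomials of bounded degree. For $\xi$ in the support of the symbol of $P_\lambda$ and $1\le t\le2$, Theorem 4.2 therefore gives
$$|\hat\mu_\Omega(t\xi)|+\lambda^{-1}|\partial_t\hat\mu_\Omega(t\xi)|\lesssim B(\Omega)+\lambda^{-1}.$$
By Plancherel's theorem and Sobolev's inequality in $t$,
$$\|M_\lambda[\mu_\Omega]\|_{L^2\to L^2}\lesssim\lambda^{1/2}(B(\Omega)+\lambda^{-1}).$$
Interpolation and (3.13) now yield
$$\|M_\lambda[\mu_\Omega]\|^p_{L^p\to L^p}\lesssim\lambda|\Omega|^{p-2}(B(\Omega)+\lambda^{-1})^2\lesssim\lambda^\epsilon.$$
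Summing over $\Omega$ gives $\|M_\lambda[\mu]\|_{L^p\to L^p}\lesssim\lambda^{2\epsilon}$ for every $\epsilon>0$. Interpolating with Lemma 4.1, we obtain (4.1) for every finite $r>p$. ∎

## 5. Stability under linear perturbations in three variables

Let $n=3$. Neither height changes when $Q$ is translated, so assume $x_0=0$ and $g(0)=0$. We may also assume $h(q_0)<\infty$.

We need a semialgebraic substitute for measure. For a semialgebraic set $S\subset[-1,1]^d$, let $V(S)$ be the supremum of the products $l_1\cdots l_d$ with the following property: there is an interval of length $l_1$ of values of $x_1$, for each of them an interval of length $l_2$ of values of $x_2$, and so on, with all resulting points in $S$. Set $V(\emptyset)=0$. By the Tarski–Seidenberg theorem, $V$ is a semialgebraic function of the parameters in any semialgebraic family of sets. By Lemma 2.1, for every $0<\delta<\frac12$,
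$$V(S)\le|S|\lesssim|\log\delta|^C(V(S)+\delta).\tag{5.1}$$

We also need two results about a real-analytic function $P\not\equiv0$ of two variables, with $P(0)=0$, $\nabla P(0)=0$ and height $h_P$.

* ([V], [IkMu].) In suitable analytic coordinates the Newton distance of $P$ equals $h_P$. Thus there are $a,b\ge0$ with $a+b=1/h_P$ such that $aj+bk\ge1$ for every monomial $w_1^jw_2^k$ occurring in $P$.
* ([K].) Let $\gamma<\min(\frac12,1/h_P)$. On a fixed neighborhood of $0$, the estimate $|\{|P'|\le\delta\}|\le C\delta^\gamma$ holds uniformly over all real-analytic $P'$ sufficiently close to $P$ on a given complex neighborhood of $0$.

We first treat the points that are not too close to the origin.

**Lemma 5.1.** Let $h_0>\max(2,h(q_0))$. There are $r_0,C_0>0$ such that for all affine $\ell$, all $0<r<r_0$ and all $\delta>0$,
$$|\{r\le|x|\le r_0:|g-\ell|\le\delta\}|\le Cr^{-C_0}\delta^{1/h_0}.$$

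**Proof.** By symmetry it suffices to work in the cone $|x|\le2|x_3|$. Choose a rational $\gamma$ and an integer $D$ with
$$1/h_0+4/D<\gamma<\min(1/2,1/h(q_0))-4/D.$$
Let $\mathcal P$ be the space of polynomials of degree at most $D$ in $w\in\mathbf R^2$. Let $P_x\in\mathcal P$ be the sum of the terms of degrees $2,\dots,D$ in the Taylor expansion of $w\mapsto g(x+(w,0))$.

For $P\in\mathcal P$, let $\rho(P)$ be the supremum of the $\rho\in[0,1]$ such that
$$V(\{|w|\le\rho:|P'(w)|\le\delta\})\le\delta^\gamma\quad\text{whenever }\|P'-P\|\le\rho\text{ and }0<\delta\le\rho.$$
This function is semialgebraic and Lipschitz. Let $Z$ be its zero set. By Karpushkin's theorem, every nonzero $P\in Z$ has a critical zero at the origin of height at least $1/\gamma$.

For such a $P$, consider the box $|w_1|\le c\epsilon^{a+1/D}$, $|w_2|\le c\epsilon^{b+1/D}$ in the coordinates of [V]. Together with (5.1), it shows that for all small $\epsilon$,
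$$V(\{|w|\le\epsilon^{1/D}:|P(w)|\le\epsilon\})\ge\epsilon^{\gamma+3/D}.\tag{5.2}$$
This is also true for $P=0$. Hence there is a positive semialgebraic function $\epsilon(P)$ on $Z$ such that (5.2) holds for all $\epsilon\le\epsilon(P)$.

We claim that for some $L$ and all small $x\ne0$ in the cone,
$$|\nabla^2g(x)|+\operatorname{dist}(P_x,Z)\ge|x|^L.\tag{5.3}$$
If not, there are a compact semialgebraic set $Z'\subset Z$ and nonzero points $x^j\to0$ in the cone such that
$$|\nabla^2g(x^j)|+\operatorname{dist}(P_{x^j},Z')=O(|x^j|^L)\quad\text{for every }L.$$
Choose $Z'$ of least dimension among sets admitting such a sequence. The function $\epsilon(\cdot)$ is continuous on $Z'\setminus Z''$ for some compact semialgebraic $Z''\subset Z'$ of smaller dimension. By Łojasiewicz's inequality, $\epsilon(P)\ge c\operatorname{dist}(P,Z'')^C$ on $Z'$, where the distance to the empty set is taken to be $1$. By minimality, $\operatorname{dist}(P_{x^j},Z'')$ is at least a fixed power of $|x^j|$ for large $j$. So if $P_j\in Z'$ is a point nearest to $P_{x^j}$, then $\epsilon(P_j)$ is at least a fixed power of $|x^j|$.

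Fix a large integer $L$. Let $\tilde g$ be the Taylor polynomial of $g$ at $0$ of degree $L+D+2$, and define $\tilde P_x$ from $\tilde g$ in the same way as $P_x$. Consider the nonzero $x$ in the cone for which $|\nabla^2\tilde g(x)|\le|x_3|^L$ and some $P\in Z$ satisfies
$$\|P-\tilde P_x\|\le|x_3|^L\le\epsilon(P).$$
They form a semialgebraic set containing $x^j$ for large $j$. By curve selection, this set contains a semialgebraic arc $x(\tau)\to0$ with $|x_3(\tau)|=\tau$.

Integrating along the arc shows that $\nabla\tilde g$ and $\tilde g$ are $O(\tau^L)$ on it, and hence so are $\nabla g$ and $g$. Now apply (5.2) with $\epsilon=r^L$ on the horizontal planes through $x(\tau)$, $r\le\tau\le2r$. We find that $|g|\le Cr^L$ on a set of measure at least $r^{1+L(\gamma+3/D)}$, and this set shrinks to the origin as $r\to0$. Thus $1/h(q_0)\le\gamma+3/D+1/L$, which is false for $L>D$. This proves (5.3).

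By Łojasiewicz's inequality, after increasing $L$ we have $|\nabla^2g(x)|+\rho(P_x)\ge|x|^L$ for $|x|\le r_0$ in the cone. Put $\beta=r^L$ and $F=g-\ell$. We may assume $\delta<\beta/10$. Cover the part of the cone where $r\le|x|\le r_0$ by cubes of side $c^2\beta\delta^{1/D}$ centered in it, with $c$ small. Consider the cube with center $x$.

If some derivative of $F$ of order at most $2$ exceeds $c\beta$ in absolute value at $x$, then $|F|\le\delta$ on a subset of the cube of measure $O((\delta/\beta)^{1/2})$.

Otherwise $\rho(P_x)\ge\beta/2$. On each horizontal slice of the cube, $F$ is then within $\delta$ of a polynomial $P'\in\mathcal P$ with $\|P'-P_x\|\le\beta/4$. By (5.1) and the definition of $\rho$, the subset has measure $O(|\log\delta|^C\delta^\gamma)$.

There are $O(\beta^{-3}\delta^{-3/D})$ cubes, and the lemma follows. ∎

**The proof of Theorem 1.4.**

Write $h^*=h^*(q_0)$, and suppose $h^*>h_0>\max(2,h(q_0))$. Choose a rational $\zeta>0$ with $1/h_0-C_0\zeta>1/h^*$. Let $\tilde g$ be a Taylor polynomial of $g$ at $0$ of degree greater than $2/\zeta$, and put
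$$S(\delta,\ell)=\{|x|\le\delta^\zeta:|\tilde g-\ell|\le\delta\}.$$
On these sets $g=\tilde g+O(\delta^2)$.

Fix a rational $h_1<h^*$ close to $h^*$. There must be arbitrarily small $\delta$ for which some $\ell$ satisfies $V(S(\delta,\ell))\ge\delta^{1/h_1}$. Otherwise (5.1) and Lemma 5.1, with $r=\delta^\zeta$, would give (1.2) with an exponent less than $h^*$. By semialgebraic choice, there is then a semialgebraic family $\ell_\delta$, defined for all small $\delta$, such that $S_\delta=S(\delta,\ell_\delta)$ has measure at least $\delta^{1/h_1}$.

We have $\nabla\ell_\delta\to0$, since otherwise $|S_\delta|=O(\delta)$. As $S_\delta$ is nonempty, it follows that $\ell_\delta\to0$. The coefficients of $\ell_\delta$ are Puiseux series in $\delta$. So we can write
$$\ell_\delta(x)=\sum_{i=1}^mu_i(\delta)L_i(x),\qquad m\le4,$$
with fixed affine functions $L_i$ and Puiseux series $u_i$ having distinct *positive* leading exponents $\beta_i$.

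We next show that the sets $S_{\tau\delta}$, $1\le\tau\le2$, overlap heavily. Apply Corollary 3.2 at scale $3\delta$, with $p=h$ slightly greater than $h^*$. By pigeonholing, there is one piece $\Omega$ such that $|\Omega\cap S_{\tau\delta}|\gtrsim\delta^{1/h_1+\epsilon}$ for a set of $\tau\in[1,2]$ of measure $\gtrsim\delta^\epsilon$. Then (3.13) gives $|\Omega|^{h-2}\lesssim\delta^{1-2/h_1-3\epsilon}$.

Let $\epsilon'>0$. Since $h^*>2$, we may take $h,h_1$ so close to $h^*$, and $\epsilon$ so small, that for small $\delta$
$$|\Omega|\le\delta^{1/h^*-\epsilon'},\qquad\int_\Omega|\{\tau\in[1,2]:x\in S_{\tau\delta}\}|\,dx\ge2\delta^{1/h^*+\epsilon'}.$$
So there is a set of $x$ of measure at least $\delta^{1/h^*+\epsilon'}$ for each of which
$$\Big|\tilde g(x)-\sum_iu_i(\delta)L_i(x)\frac{u_i(\tau\delta)}{u_i(\delta)}\Big|\le2\delta\tag{5.4}$$
on a set of $\tau$ of measure at least $\delta^{2\epsilon'}$.

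As $\delta\to0$, the quotients in (5.4) converge to $\tau^{\beta_i}$ in $C^\infty[1,2]$. The Wronskian of $1,\tau^{\beta_1},\dots,\tau^{\beta_m}$ does not vanish on $[1,2]$. The one-dimensional sublevel set estimate therefore bounds every coefficient of the linear combination in (5.4) by $C\delta^{1-8\epsilon'}$. In particular this bounds the constant coefficient $\tilde g(x)$.

Hence $|g|\le C\delta^{1-8\epsilon'}$ on a set of measure at least $\delta^{1/h^*+\epsilon'}$ which shrinks to the origin. Since $h(q_0)<h_0$, this forces $(1-8\epsilon')/h_0\le1/h^*+\epsilon'$. For small $\epsilon'$ this contradicts $h_0<h^*$. ∎

**The proof of Theorem 1.1.**

By Theorem 1.4, $p>h^*(q)$ for every $q\in\operatorname{supp}\phi$. So each such $q$ has a neighborhood on which (1.2) holds with some exponent $h<p$. Take a finite partition of unity subordinate to these neighborhoods and apply Theorem 1.3. ∎

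## 6. Counterexamples

We use the standard test function. Let $\ell(x)=\ell(0)+v\cdot x$, with $|v|\le1$ and $|\ell(0)|\sim1$. Let $f$ be the indicator of $\{|y|\le C:|y_{n+1}-v\cdot y'|\le2\delta\}$, and choose $t=(y_{n+1}-v\cdot y')/\ell(0)$. On a set of $y$ of measure $\sim1$, this shows that $Mf(y)$ is at least the $\phi\,d\sigma$ measure of the part of $Q$ where $|g-\ell|\le\delta$.

So if $\phi(q_0)>0$ and $M$ is bounded on $L^p$, then on a neighborhood $U$ of $x_0$,
$$|\{x\in U:|g-\ell|\le\delta\}|\le C\delta^{1/p}\tag{6.1}$$
uniformly in such $\ell$. At a transversal point this covers all $\ell$ near $g(x_0)$, and the other $\ell$ give measure $O(\delta)$ when $U$ is small. Hence $\max(2,p)\ge h^*(q_0)$, as stated in section 1.

In both examples below, $Q$ is the graph of $g$ over a small neighborhood of $x_0=0$, with $g(0)=1$ and $\phi(q_0)>0$. We will use the fact that near a point where $\nabla^2g\ne0$, the function $\operatorname{dist}(\cdot,H)^{-1/p}$ is integrable for every $H$ and every $p>2$. The same holds near any point at which $H$ is not the tangent plane. It suffices to treat the lowest dimension in each case, since one can add variables on which $g$ does not depend.

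**The proof of Theorem 1.2a).**

Let $\chi\ge0$ be smooth, $1$-periodic, zero on $[0,\frac12]$ and not identically zero. Define smooth functions $b$ and $\beta$ by
$$b(u)=e^{-1/u^2},\qquad\beta''(u)=e^{-1/|u|}\chi(1/|u|)+e^{-1/u^4},\qquad\beta(0)=\beta'(0)=0.$$
For $(u,w)\in\mathbf R\times\mathbf R^3$, let
$$g(u,w)=1+\beta(u)+(|w|^2-b(u))^k.$$

For small $u$ we have $\beta(u)\gtrsim u^2e^{-2/|u|}\ge b(u)^k$. Hence $g-1\gtrsim|w|^{2k}$, and $(g-1)^{-1/p}$ is integrable for $p>2k/3$.

The Hessian of $g$ vanishes only at the origin. Indeed, if $|w|^2\ne b(u)$, the second derivative in a unit $w$ direction orthogonal to $w$ is $2k(|w|^2-b(u))^{k-1}\ne0$. If $|w|^2=b(u)$ and $u\ne0$, then $\partial_u^2g=\beta''(u)>0$. This proves the integrability assertion for every $H$.

Now let $\delta_j=e^{-j^4}$ and $I_j=[1/(j+\frac12),1/j]$. On $I_j$ we have $\beta''\le\delta_j$. Let $\ell_j(u)$ be the tangent line of $1+\beta$ at $1/j$. Then $|g-\ell_j|\le2\delta_j$ on the set
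$$u\in I_j,\qquad\big||w|^2-b(u)\big|\le\delta_j^{1/k}.$$
This set has measure at least $e^{-Cj^2}\delta_j^{1/k}=\delta_j^{1/k+o(1)}$. So (6.1) forces $p\ge k$. ∎

**The proof of Theorem 1.2b).**

Write $x=(u,x_2,\dots,x_5)$ and $w=(x_2-u^2,\dots,x_5-u^5)\in\mathbf R^4$. The change of variables $x\mapsto(u,w)$ preserves measure. Let
$$g(x)=1+u^{232}+(|w|^2-u^{58})^4.$$
Then $g-1\sim u^{232}+|w|^8$, so $1/h(q_0)=\frac1{232}+\frac12$ and $h(q_0)<2$.

The set where $\nabla^2g=0$ is algebraic. So each of its points near the origin is joined to the origin by a piecewise smooth arc inside it. Along such an arc $\nabla g=0$ and $g=1$. Since $g>1$ away from the origin, the origin is an isolated point of this set. This proves the integrability assertion for every $H$ and every $p>2$.

For small $r>0$, let $\sum_{i=0}^5t_iu^i$ be the Taylor polynomial of degree $5$ of $u^{232}$ at $u=r$. Its coefficients satisfy $|t_i|\lesssim r^{232-i}$. Put $\ell(x)=1+t_0+t_1u+\sum_{i=2}^5t_ix_i$. Then
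$$g-\ell=\Big(u^{232}-\sum_{i=0}^5t_iu^i\Big)-\sum_{i=2}^5t_i(x_i-u^i)+(|w|^2-u^{58})^4.$$
Consider the set
$$|u-r|\le r^5,\qquad\big||w|^2-u^{58}\big|\le r^{64}.$$
On it $|w|\sim r^{29}$, and the three terms are $O(r^{226}r^{30})$, $O(r^{227}r^{29})$ and $O(r^{256})$ respectively. So $|g-\ell|\lesssim r^{256}$ there. The set has measure $\sim r^5\cdot r^{58}\cdot r^{64}=r^{127}$. Thus (6.1) forces $p\ge256/127$. ∎
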